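\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Almost collinear triples and the Motzkin--Schmidt problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among any $N$ points in the unit square there are three
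which lie in a strip of width $o(1/N)$. This answers a question of
Motzkin and Schmidt. It follows that among any $N$ points in the unit
cube of $\R^d$ there are $d+1$ in a slab of width $o(1/N)$. We also prove
that a nonempty stationary line process without parallel lines contains
triples of lines which are arbitrarily close to being concurrent. The
proofs adapt the mechanism of directional expansion from ergodic theory,
and combine it with a correspondence principle which rescales an
arrangement of lines separately around each of its crossings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Almost collinear triples}

A classical theme in discrete geometry is that a large set of points in a
bounded region must contain a nearly degenerate triangle. There are two
natural ways to measure degeneracy, by area and by width.

Area leads to Heilbronn's problem. Roth~\cite{Roth51} showed that $N$
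points in the unit square always span a triangle of area $o(1/N)$. After
work of Schmidt~\cite{Schmidt}, Roth~\cite{Roth72}, and Koml\'os, Pintz
and Szemer\'edi~\cite{KPS}, the bound $N^{-7/6+o(1)}$ was reached by
Cohen, Pohoata and Zakharov~\cite{CPZ1,CPZ2}.

This paper concerns width. Let $w(N)$ be the least number such that every
set of $N$ points in $[0,1]^2$ has three points in a closed strip of that
width. Cutting the square into fewer than $N/2$ parallel strips gives
$w(N)=O(1/N)$. Motzkin and Schmidt asked whether
\[
        w(N)=o(1/N);
\]
see Beck~\cite{Beck}, who obtained a positive answer for point sets which
are spread evenly over the square. The results on Heilbronn's problem do
not answer the question. The width of a triangle is twice its area divided
by its longest side, and the small triangles found there may have small
diameter. To our knowledge, no bound of smaller order than $1/N$ was known
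for arbitrary sets.

\begin{theorem}
\label{thm:main}
For every $\varepsilon>0$ there is $N_0$ such that every set of
$N\geq N_0$ points in $[0,1]^2$ has three points in a strip of width
$\varepsilon/N$.
\end{theorem}

Equivalently, if no line meets three members of a family of unit discs
contained in a disc of radius $R$, then the family has $o(R)$ members. The
proof uses compactness, and we do not obtain a rate.

\subsection{Directional expansion and line processes}

Our starting point is the method of Bj\"orklund and
Fish~\cite{BF24,BF26} for showing that a set, swept along a suitable
direction of an ergodic action, fills almost the whole space. They bound
the part of a vector which is fixed by a direction by averaging over a
family of directions. The off-diagonal correlations disappear in the
average, and only a small diagonal term is left. Expansion then follows
from the Cauchy--Schwarz inequality, in the form
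\begin{equation}
\label{eq:expansion}
        \Bigl(\int h\,dm\Bigr)^2\leq m(\{h>0\})\int h^2\,dm
        \qquad(h\geq0).
\end{equation}

We use this mechanism for the translation action of $\R^2$ on arrangements
of lines. By duality, almost collinear points correspond to almost
concurrent lines, and each line is fixed by the translations in its own
direction. A \emph{stationary line process} is a random locally finite set
of lines in the plane whose law is invariant under translations.

\begin{theorem}
\label{thm:lines}
Consider a stationary line process which almost surely is nonempty and has
no two parallel lines. Then, almost surely, for every $\varepsilon>0$ some
disc of radius $\varepsilon$ meets three of the lines.
\end{theorem}

Here is an outline of the proof. In an ergodic process, lines with
different directions are uncorrelated. By \eqref{eq:expansion}, the lines
with directions in a fixed range miss a transversal segment of length $R$
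with probability $O(1/R)$. If there are no almost concurrent triples, then
a crossing at angle $1/R$ forces such an empty segment. These crossings
are so frequent that they must share their empty segments, and hence occur
in dense bundles. A logarithmic divergence shows that the bundles are
unusually close to parallel. They therefore persist for longer than the
second moment of the process allows.

No theorem of \cite{BF24,BF26} is needed below, and several other
ingredients have a history of their own. The second moment identity for
line processes is due to Davidson~\cite{Davidson} and
Krickeberg~\cite{Krickeberg}; we include its proof.
Kallenberg~\cite{Kallenberg} showed that a process as in
Theorem~\ref{thm:lines} need not be a mixture of Poisson processes.
Comparing the empty regions determined by close pairs with an $L^2$
estimate goes back to Roth~\cite{Roth72}, and the logarithmic gain is in
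the spirit of Schmidt~\cite{Schmidt}.

\subsection{Obstructions}

Two examples indicate what a proof of Theorem~\ref{thm:main} has to
overcome. First, a parabola in $\mathbb F_q^2$ has $q$ points, no three of
them collinear. Thus the analogous statement is false in a plane with only
one scale.

Second, Theorem~\ref{thm:lines} fails if parallel lines are allowed.
Consider the graphs of the functions
\[
        \ell_\pm(t)=\pm t+8m,\qquad \ell_0(t)=2+8m\qquad(m\in\Z).
\]
For any choice of one function from each family,
$|\ell_++\ell_--2\ell_0|\geq4$. A random translate of this periodic
arrangement is a stationary line process without almost concurrent
triples.

A limit of counterexamples to Theorem~\ref{thm:main} may look like this,
since clusters of points give families of lines which become parallel.
Magnifying a cluster may produce the same picture again. We deal with all
magnifications at once, by rescaling the arrangement around each crossing
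according to the angle of that crossing. We show that the resulting limits
are still governed by stationary processes. Every typical line must then
have companions at much smaller angles. This leads to a contradiction,
because each generation of companions needs a fixed share of the plane for
its own crossings.

\subsection{Higher dimensions}

Theorem~\ref{thm:main} extends to almost coplanar points.

\begin{corollary}
For fixed $d\geq2$, every set of $N$ points in $[0,1]^d$ has $d+1$ points
in a slab of width $o(1/N)$.
\end{corollary}

\begin{proof}
Let $d\geq3$. Choose a $(d-3)$-flat through $d-2$ of the points, and
project orthogonally along it onto $\R^3$, so that it goes to the origin.
The other points have images $z$ with $|z|\leq\sqrt d$. We need a plane
through the origin at distance $o(1/N)$ from three of them. This is
trivial if one image is zero or two are proportional. Otherwise, after
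permuting coordinates, at least a third of the images satisfy
$|z_1|,|z_2|\leq|z_3|$. Apply Theorem~\ref{thm:main} to the points
$(z_1/z_3,z_2/z_3)\in[-1,1]^2$. It gives $a_1,a_2,a_3$ with
$a_1^2+a_2^2=1$ such that $a_1z_1+a_2z_2+a_3z_3=o(1/N)$ for three images.
\end{proof}

\subsection{More than three points}

Our argument depends on the fact that two nearby lines exclude every third
line. It does not answer the following question, which is closely related
to the tube occupancy problems of Carbery~\cite{Carbery} and of Demeter
and Zhang~\cite{DZ}.

\begin{question}
Let $k\geq4$. Does every set of $N$ points in the unit square have $k$
points in a strip of width $o(1/N)$?
\end{question}

\setcounter{tocdepth}{2}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Reduction to sparse configurations}

We regard a nonvertical line as the trajectory of a particle moving on
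$\R$ with constant velocity. A \emph{configuration} is a locally finite
integer-valued measure on $\R^2$. Its atoms, repeated according to
multiplicity, are called \emph{particles}. The particle $p=(u_p,b_p)$ has
velocity $u_p$, and its position at time $t$ is $\ell_p(t)=b_p+u_pt$. We
write
\[
        \Delta_{pq}(t)=\ell_q(t)-\ell_p(t),\qquad \sigma_{pq}=|u_q-u_p|,
\]
and call $|\Delta_{pq}(t)|$ the \emph{distance} between $p$ and $q$ at
time $t$, and $\sigma_{pq}$ their \emph{relative speed}.

\subsection{Sparse configurations}

\begin{definition}
A configuration is \emph{sparse} if, at every time $t\in\R$, every open
interval of length one contains the positions of at most two particles.
\end{definition}

In a sparse configuration, an interval of length $\ell\geq1$ never holds
more than $4\ell$ particles. The set $\X$ of sparse configurations is
closed under vague limits, and is therefore compact and metrizable. The
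maps
\[
        T_{s,y}(u,b)=(u,b+us-y)\qquad(s,y\in\R)
\]
induce a continuous action of $\R^2$ on $\X$, which translates the
trajectories in the plane. A measure on $\X$ is \emph{stationary} if it is
invariant under this action. The maps
\begin{equation}
\label{eq:frame}
        (u,b)\longmapsto(\alpha u+\beta,\,b+\delta)\qquad(\alpha\neq0)
\end{equation}
also act continuously on $\X$. We call them \emph{changes of frame}.

Two particles $p,q$ \emph{collide} at time $t$ if $|\Delta_{pq}(t)|<1/2$,
and we then call $q$ the \emph{partner} of $p$. If $\sigma_{pq}>0$, they
collide during an interval of time of length $1/\sigma_{pq}$.

\begin{lemma}
\label{lem:collision}
In a sparse configuration, a particle has at most one partner at any time.
If $p$ and $q$ collide at time $t$ and $\sigma_{pq}>0$, then every third
particle $x$ satisfies
\[
        \sigma_{px}\leq2\sigma_{pq}|\Delta_{px}(t)|.
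\]
\end{lemma}

\begin{proof}
The first assertion is immediate from sparseness. If the inequality fails,
then $\ell_x(t')=\ell_p(t')$ at a time $t'$ with
$|t'-t|<1/(2\sigma_{pq})$. Hence $|\Delta_{pq}(t')|<1$, and the three
particles lie in an open unit interval at time $t'$.
\end{proof}

\subsection{Removing close pairs}

\begin{lemma}
\label{lem:counterexample}
Suppose that Theorem~\ref{thm:main} is false. Then there are $c>0$,
numbers $L_n\to\infty$, and sparse finite sets
$P_n\subset[0,1]\times[0,L_n]$ with $|P_n|/L_n\to c$, such that for every
fixed $K$,
\begin{equation}
\label{eq:separation}
        \inf\bigl\{L_n\sigma_{pq}:p\neq q\in P_n,\
        |\Delta_{pq}(t)|\leq K\text{ for some }|t|\leq L_n\bigr\}
        \longrightarrow\infty .
\end{equation}
\end{lemma}

\begin{proof}
There are $c>0$ and arbitrarily large sets $Q\subset[0,1]^2$ with no three
points in a closed strip of width $1/L$, where $L=|Q|/c$. For distinct
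$p,q,x\in Q$, the distance from $q$ to the line $px$ exceeds $1/L$. Thus
the angle between the lines $pq$ and $px$ satisfies
\begin{equation}
\label{eq:angle}
        \angle(pq,px)>\frac1{L|p-q|}.
\end{equation}
For fixed $p$, the arcs of length $1/(L|p-q|)$ in $\R/\pi\Z$ centred at
the directions of the lines $pq$ are therefore disjoint. Hence
\begin{equation}
\label{eq:energy}
        \sum_{q\neq p}\frac1{|p-q|}\leq\pi L .
\end{equation}

Fix $A\geq1$. We claim that only $o(L)$ points $p\in Q$ have another point
$p^*\in Q$ with $|p-p^*|\leq A/L$. Divide $\R/\pi\Z$ into $O(A)$ arcs of
length at most $1/(2A)$. Let $p_1,\ldots,p_m$ be the points for which the
direction of $pp^*$ lies in a given arc. Let $h$ be the coordinate
orthogonal to some direction in this arc, and order the points by $h$. By
\eqref{eq:angle},
\[
        |p_i-x|\leq\pi A\,|h(p_i)-h(x)|\qquad(x\in Q\setminus\{p_i,p_i^*\}).
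\]
The numbers $h(p_{i+j})-h(p_i)$ are nondecreasing in $j$, and at most one
$p_{i+j}$ equals $p_i^*$. Thus \eqref{eq:energy} gives
\[
        \sum_{j=2}^{m-i}\frac1{h(p_{i+j})-h(p_i)}\leq\pi^2AL .
\]
For fixed $j$ we have $\sum_{i\leq m-j}(h(p_{i+j})-h(p_i))\leq2j$. Summing
over $i$ and using Cauchy--Schwarz, we obtain
\[
        \sum_{2\leq j\leq m/2}\frac{m^2}{8j}\leq\pi^2ALm .
\]
Hence $m\log m=O(AL)$, and the claim follows.

Let $A$ tend to infinity sufficiently slowly. After deleting $o(L)$
points, all Euclidean distances in $Q$ exceed $A/L$. Put
$P=\{(x,Ly):(x,y)\in Q\}$. This set is sparse, because the strip
$\{(x,y):s<Ly+tx<s+1\}$ has width at most $1/L$. If
$|\Delta_{pq}(t)|\leq K$ and $|t|\leq L$, then the corresponding points of
$Q$ are at most $2\sigma_{pq}+K/L$ apart. Therefore
$L\sigma_{pq}\geq(A-K)/2$, which proves \eqref{eq:separation}.
\end{proof}

\subsection{The collision measure}
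\label{subsec:collision-measure}

Let $P=P_n$ and $L=L_n$ be as in Lemma~\ref{lem:counterexample}. Put
\[
        \Omega=P\times[-L,L],\qquad
        \omega=L^{-2}\,(\text{counting measure}\otimes\Leb),
\]
so that $\omega(\Omega)\to2c$. Let $\Omega^*$ be the set of
$(p,t)\in\Omega$ such that $p$ has a partner $q$ at time $t$. The
involution $(p,t)\mapsto(q,t)$ of $\Omega^*$ preserves $\omega$. For large
$n$ we have $u_q\neq u_p$, by \eqref{eq:separation}, and we define
\begin{equation}
\label{eq:view}
        \xi_{p,t}=\Bigl\{\Bigl(\frac{u_x-u_p}{u_q-u_p},\,
        \Delta_{px}(t)\Bigr):x\in P\Bigr\}.
\end{equation}
This is the configuration seen from $p$, in units in which its partner has
velocity one. By Lemma~\ref{lem:collision}, it belongs to the compact set
$\X_*$ of sparse configurations which have a particle at the origin and
are supported in $\{(v,y):|v|\leq1+2|y|\}$.

Let $\gamma_n$ be the image of $\omega|_{\Omega^*}$ under
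$(p,t)\mapsto\xi_{p,t}$. We pass to a subsequence along which $\gamma_n$
converges weakly to a finite measure $\gamma$ on $\X_*$, and call $\gamma$
the \emph{collision measure}.

\subsection{The two main steps}

The first step concerns stationary configurations only. Its proof occupies
Section~\ref{sec:stationary}.

\begin{proposition}
\label{prop:parallel}
In a stationary random sparse configuration, almost surely every particle
shares its velocity with another particle.
\end{proposition}

The second step transfers such statements to $\gamma$. It is proved in
Section~\ref{sec:correspondence}, using estimates from
Section~\ref{sec:trajectories}.

\begin{proposition}
\label{prop:transfer}
Let $\mathcal N\subset\X$ be a Borel set which is invariant under changes
of frame and null for every stationary probability measure. Then
$\gamma(\mathcal N)=0$.
\end{proposition}

The two propositions are combined in Section~\ref{sec:completion}.

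%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Stationary configurations}
\label{sec:stationary}

Suppose that Proposition~\ref{prop:parallel} fails. Keep only the
particles which do not share their velocity and whose velocity lies in a
suitable bounded interval, and pass to an ergodic component. We obtain an
ergodic stationary sparse configuration $\xi$ which is almost surely
nonempty, and whose velocities are distinct and uniformly bounded. We
shall show that no such $\xi$ exists.

The intensity measure of $\xi$ has the form $\mu=\nu\otimes\Leb$, where
$0<\nu(\R)\leq2$. The measure $\nu$ has no atoms, since the expected
number of particles with a given velocity is at most one. In this section,
constants $C$ may depend on the law of $\xi$ and on the sets $I,J,I'$
chosen below, but on no other parameter. Positions and distances refer to
time zero unless a time is specified.

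Let $f(p,\xi)\geq0$ be a function of a particle and the configuration
which is invariant under spatial translations. Its \emph{density} is
\[
        \langle f\rangle=\E\sum_{p:\,0\leq b_p<1}f(p,\xi).
\]
If $f_t$ denotes the same function evaluated after all particles have
moved for time $t$, then
\begin{equation}
\label{eq:time}
        \langle f_t\rangle=\langle f\rangle .
\end{equation}
This follows from stationarity by summing over a long spatial interval,
since the displacements are bounded.

\subsection{Second moments and expansion}

\begin{lemma}
\label{lem:second-moment}
For every Borel function $f\geq0$,
\[
        \E\sum_{p\neq q}f(p,q)=\iint f\,d\mu\,d\mu .
\]
Consequently, every bounded Borel set $B\subset\R^2$ satisfies
\[
        \Var\xi(B)=\mu(B),\qquad
        \Prob(\xi(B)=0)\leq\frac1{1+\mu(B)} .
\]
\end{lemma}

\begin{proof}
The left side defines a locally finite measure on pairs $(u,b),(u',b')$
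with $u\neq u'$. Such a pair is determined by $u$, $u'$ and the point
$z\in\R^2$ where the trajectories cross. By stationarity, the measure is
invariant under translations of $z$. Since $dz=db\,db'/|u-u'|$, it has the
form $\kappa(du,du')\,db\,db'$.

Let $U$ be an interval. By the ergodic theorem, $K^{-1}\xi(U\times[0,K])$
converges almost surely as $K\to\infty$, and it is bounded by $4$. The
limit is invariant under spatial translations. It is also invariant under
time translations, because the velocities are bounded. By ergodicity it
equals $\nu(U)$. The diagonal $p=q$ contributes $O(1/K)$ to the following
limit, so
\[
        \kappa(U\times U')
        =\lim_{K\to\infty}K^{-2}\,
        \E\bigl[\xi(U\times[0,K])\,\xi(U'\times[0,K])\bigr]
        =\nu(U)\nu(U').
\]
This proves the first identity. It gives
$\E\,\xi(B)^2=\mu(B)^2+\mu(B)$, and the last assertion is
\eqref{eq:expansion} with $h=\xi(B)$.
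\end{proof}

\subsection{Slow collisions}

Choose disjoint compact intervals $I,J$ of positive $\nu$-measure, and let
$d>0$ be the distance between them. Let $I'\subset I$ be a Borel set with
$\nu(I')>0$. A particle $p$ is \emph{$r$-slow} if it has a partner $q$
with $u_p,u_q\in I'$ and $\sigma_{pq}\leq r$. Partners are unique, so by
Lemma~\ref{lem:second-moment} the density of $r$-slow particles is
\[
        e(r)=(\nu\otimes\nu)\{(u,u')\in I'\times I':|u-u'|\leq r\}.
\]

\begin{lemma}
\label{lem:slow}
For all sufficiently small $r$, the probability that $[0,d/(2r))$ contains
an $r$-slow particle is at most $Cr$, and
\[
        C^{-1}r\leq e(r)\leq Cr .
\]
Moreover, $\nu|_I$ is absolutely continuous.
\end{lemma}

\begin{proof}
Put $R=d/(2r)$. If $[0,R)$ contains an $r$-slow particle, then
$\xi(J\times[0,R))=0$ by Lemma~\ref{lem:collision}. By
Lemma~\ref{lem:second-moment}, this has probability at most
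$1/(\nu(J)R)$. As $[0,1)$ holds at most four particles, $e(r)\leq Cr$
follows. For the lower bound, split $I$ into $O(1/r)$ intervals of length
at most $r$ and apply Cauchy--Schwarz to their $\nu|_{I'}$-measures.

Now take $I'=I$. The functions $u\mapsto r^{-1}\nu(I\cap[u,u+r])$ have
squared $L^2$ norm at most $e(r)/r\leq C$, and converge weakly to
$\nu|_I$. Thus $\nu|_I$ has a derivative in $L^2$.
\end{proof}

From now on we fix $I'\subset I$ of positive $\nu$-measure on which this
derivative is bounded.

\subsection{Crowded boxes}

For a particle $p$ with $u_p\in I'$ and for $\rho,\ell>0$, put
\[
        n_{\rho,\ell}(p)=\#\{q:u_q\in I',\ \sigma_{pq}\leq\rho,\
        |b_q-b_p|\leq\ell\}.
\]
Set $n_{\rho,\ell}(p)=0$ if $u_p\notin I'$.

\begin{lemma}
\label{lem:crowded}
There is $C_1\geq1$ such that, for all $\rho,\ell>0$,
\[
        \bigl\langle n_{\rho,\ell}\,
        1_{\{n_{\rho,\ell}\geq C_1\rho\ell\}}\bigr\rangle\leq72 .
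\]
\end{lemma}

\begin{proof}
Tile $\R^2$ by rectangles $B$ of size $\rho\times\ell$. Let $B^*$ be the
union of $B$ and its eight neighbours, intersected with $I'\times\R$. By
the choice of $I'$, there is $C_1$ such that $2\mu(B^*)\leq C_1\rho\ell$
for all $B,\rho,\ell$. Then
\[
        \sum_{p\in B}n_{\rho,\ell}(p)1_{\{n_{\rho,\ell}(p)\geq C_1\rho\ell\}}
        \leq\xi(B^*)^2\,1_{\{\xi(B^*)\geq2\mu(B^*)\}}
        \leq4\bigl(\xi(B^*)-\mu(B^*)\bigr)^2 .
\]
The right side has expectation $4\mu(B^*)$. The sum of these expectations
over the rectangles in $\R\times[0,\ell)$ is $36\nu(I')\ell\leq72\ell$.
\end{proof}

\subsection{Counting the slow particles}

\begin{proof}[Proof of Proposition~\ref{prop:parallel}]
We contradict the lower bound for $e(r)$. Fix
$\delta,\beta,\varepsilon\in(0,1)$ and integers $j\geq4C_1$ and $S\geq1$.
Let $k$ be one of the $S$ smallest powers of two which exceed
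$\varepsilon^{-2}$. Let $r$ be sufficiently small in terms of
$\delta,\beta,\varepsilon,j,S$, and put $\rho=\varepsilon kr$. An $r$-slow
particle $p$, with partner $q$, has at least one of the following types.
\begin{enumerate}[label=(\roman*)]
\item $\sigma_{pq}\leq\delta r$.
\item Fewer than $2\beta k$ of the $r$-slow particles are within distance
$k$ of $p$.
\item At least $\beta k$ particles $x$ within distance $k$ of $p$ satisfy
$\sigma_{px}>\rho$.
\item $\sigma_{pq}>\delta r$ and $n_{r,2/r}(p)\geq j$.
\item $\sigma_{pq}>\delta r$, $n_{r,2/r}(p)<j$ and
$n_{\rho,k}(p)\geq\beta k$.
\end{enumerate}
Indeed, if (ii) and (iii) both fail, then $n_{\rho,k}(p)\geq\beta k$.

\smallskip
\emph{Types (i) and (ii).} Type (i) has density
$e(\delta r)\leq C\delta r$. The interval $[0,k)$ holds at most $2\beta k$
particles of type (ii). By Lemma~\ref{lem:slow}, the probability that it
holds any is at most $Cr$. Thus type (ii) has density at most $C\beta r$.

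\smallskip
\emph{Type (iii).} Fix an $r$-slow particle $p$. For each of our values of
$k$, let $Y_k$ be the set of particles $x$ within distance $k$ of $p$ with
$\sigma_{px}>\varepsilon kr$. The whole collision between $p$ and any such
$x$ takes place at times $|t|\leq2/(\varepsilon r)$. Collisions of $p$ do
not overlap, so
\[
        \sum_{x\in\bigcup_kY_k}\frac1{\sigma_{px}}\leq\frac4{\varepsilon r}.
\]
If $x\in Y_k$, then $k\geq\sigma_{px}/(2r)$ by Lemma~\ref{lem:collision}.
Summing a geometric series gives
\[
        \sum_k\frac{|Y_k|}k
        \leq\sum_{x\in\bigcup_kY_k}\frac{4r}{\sigma_{px}}
        \leq\frac{16}\varepsilon .
\]
Hence $p$ has type (iii) for at most $16/(\varepsilon\beta)$ values of
$k$. We may therefore choose $k$ so that type (iii) has density at most
$Cr/(\varepsilon\beta S)$.

\smallskip
\emph{Type (iv).} Put $T=j/(2C_1r^2)$ and $\ell=2/r+rT$, so that
$C_1r\ell\leq j$. Suppose that $p$ has type (iv) at some time in $[0,T]$.
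Then $n_{r,\ell}(p)\geq j$ at time zero. Each partner with which $p$ has
type (iv) during $[0,T]$ is counted by $n_{r,\ell}(p)$, and the collision
with it lasts at most $1/(\delta r)$. By \eqref{eq:time} and
Lemma~\ref{lem:crowded}, type (iv) has density at most
\[
        \frac1T\cdot\frac{72}{\delta r}\leq\frac{Cr}{\delta j}.
\]

\smallskip
\emph{Type (v).} Now put $T=\beta k/(2C_1\rho^2)$ and $\ell=k+\rho T$.
Since $r$ is small, $C_1\rho\ell\leq\beta k$. Since $k>\varepsilon^{-2}$,
we also have $rT\leq1/r$. Suppose that $p$ has type (v) at a time
$t\in[0,T]$. Then $n_{\rho,\ell}(p)\geq\beta k$ at time zero, and by
Lemma~\ref{lem:crowded} such particles have density at most
$72/(\beta k)$. Every partner which makes $p$ $r$-slow during $[0,T]$ is
within distance $1/2+rT\leq2/r$ of $p$ at time $t$. There are thus fewer
than $j$ such partners, and $p$ has type (v) for a total time of at most
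$j/(\delta r)$ in $[0,T]$. By \eqref{eq:time}, type (v) has density at
most
\[
        \frac1T\cdot\frac{72}{\beta k}\cdot\frac j{\delta r}
        \leq\frac{Cj\varepsilon^2r}{\delta\beta^2}.
\]

\smallskip
Adding the five bounds and using Lemma~\ref{lem:slow}, we find that
\[
        C^{-1}\leq\delta+\beta+\frac1{\varepsilon\beta S}
        +\frac1{\delta j}+\frac{j\varepsilon^2}{\delta\beta^2}.
\]
This is false if we choose first $\delta$ and $\beta$ small, then $j$
large, then $\varepsilon$ small, and finally $S$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Suppose that, for some $\varepsilon>0$, with positive probability no disc
of radius $\varepsilon$ meets three lines. Condition on this invariant
event, and rescale so that $\varepsilon=1$. There is at most one vertical
line, so by stationarity there is almost surely none. The lines are then
the trajectories of a nonempty stationary sparse configuration with
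distinct velocities, contrary to Proposition~\ref{prop:parallel}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Expansion along a trajectory}
\label{sec:trajectories}

For the rest of the paper we assume that Theorem~\ref{thm:main} is false,
and use the notation of Subsection~\ref{subsec:collision-measure}.
Constants $C$ are now absolute. All estimates are asserted for $n$
sufficiently large in terms of the other parameters. In particular, by
\eqref{eq:separation}, particles within a fixed distance of each other at
a time $|t|\leq L$ have distinct velocities.

\subsection{Counting at a fixed time}

For $K\geq1$ and $\xi\in\X$, define the Fej\'er average
\[
        F_K(\xi)=\frac1K\int\Bigl(1-\frac{|y|}K\Bigr)_+\,d\xi(v,y).
\]
On $\X_*$, this function is continuous and at least $1/K$. Call
$(p,t)\in\Omega$ \emph{$K$-extreme} if $p$ has the largest or the smallest
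velocity among the particles within distance $K$ of it at time $t$.

\begin{lemma}
\label{lem:fixed-time}
Let $K,m\geq1$.
\begin{enumerate}
\item The pairs $(p,t)$ such that at most $m$ particles are within
distance $K$ of $p$ at time $t$ have $\omega$-measure at most $Cm/K$.
\item The $K$-extreme pairs have $\omega$-measure at most $C/K$.
\item $\int F_K^{-1}\,d\gamma_n\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $|t|\leq L$. All positions lie in $[-L,2L]$, which we cover by
$O(L/K)$ disjoint intervals of length $K/2$. Each interval holds at most
$m$ particles as in (1), and at most two as in (2). If an interval holds
$M$ particles, then $F_K(\xi_{p,t})\geq M/(2K)$ for each of them that has
a partner, so the reciprocals add up to at most $2K$. Now sum over the
intervals and integrate in $t$.
\end{proof}

\subsection{Intermediate velocities}

The next lemma is our second use of \eqref{eq:expansion}. It shows that a
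single nearby particle forces a positive density of particles with
intermediate velocities. The bound is uniform in the scale $k$.

Let $E(K,k,\theta)$ be the set of $(p,t)\in\Omega$ for which there is
$q\neq p$ with $|\Delta_{pq}(t)|\leq K$ and
\begin{equation}
\label{eq:witness}
        \#\bigl\{x\neq p:|\Delta_{px}(t)|\leq k,\
        u_x\text{ lies between }u_p\text{ and }u_q\bigr\}<\theta k .
\end{equation}
Here the endpoints $u_p$ and $u_q$ are allowed.

\begin{lemma}
\label{lem:intermediate}
If $K\geq1$, $k\geq4K$ and $\theta>0$, then
$\omega(E(K,k,\theta))\leq CK\theta$.
\end{lemma}

\begin{proof}
Fix $p$. Let $\mathcal F$ be the set of $q$ with $u_q>u_p$ for which
$|\Delta_{pq}(t_q)|\leq K$ and \eqref{eq:witness} hold at some time
$t_q\in[-L,L]$. The case $u_q<u_p$ is symmetric. For $q\in\mathcal F$, put
\[
        W_q=\{t:|\Delta_{pq}(t)|\leq k/4\}.
\]
This interval has length $k/(2\sigma_{pq})$ and contains $t_q$. By
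\eqref{eq:separation}, it is contained in $[-2L,2L]$.

Suppose that $x\in\mathcal F$, that $\sigma_{px}\leq\sigma_{pq}$, and that
$W_x$ meets $W_q$. Then
\[
        |\Delta_{px}(t_q)|\leq k/4+\sigma_{px}|W_q|\leq k .
\]
By \eqref{eq:witness}, there are fewer than $\theta k$ such $x$ for each
$q$. Hence $h=\sum_{q\in\mathcal F}1_{W_q}$ satisfies
$\int h^2\leq2\theta k\int h$. Inequality \eqref{eq:expansion} gives
$\int h\leq8\theta kL$, that is,
\[
        \sum_{q\in\mathcal F}\frac1{\sigma_{pq}}\leq16\theta L .
\]
Each $q$ is within distance $K$ of $p$ for a time $2K/\sigma_{pq}$. The
lemma follows by summing over the at most $4L$ particles $p$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The correspondence principle}
\label{sec:correspondence}

The unit of velocity in \eqref{eq:view} changes from one collision to the
next, and the number of relevant scales is unbounded as $n\to\infty$. To
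obtain a finite stationary measure, we must show that only boundedly many
scales matter near any given point of the plane.

\subsection{Balanced collisions}

Let $(p,t)\in\Omega^*$, let $q$ be the partner of $p$, and put
$\sigma=\sigma_{pq}$. Write $u_-<u_+$ for the two velocities. We call
$(p,t)$ \emph{$(K,k,\theta)$-balanced} if each of the intervals
\[
        [u_--2K\sigma,\,u_-]\qquad\text{and}\qquad[u_+,\,u_++2K\sigma]
\]
contains the velocities of at least $\theta k$ particles $x$ with
$|\Delta_{px}(t)|\leq k+1/2$.

\begin{lemma}
\label{lem:balanced}
For every $\varepsilon>0$ there are $K\geq1$ and $\theta>0$ such that, for
every $k\geq4K$ and all large $n$, the elements of $\Omega^*$ which are
not $(K,k,\theta)$-balanced have measure at most $\varepsilon$.
\end{lemma}

\begin{proof}
Discard $(p,t)$ if either $(p,t)$ or $(q,t)$ is $K$-extreme or belongs to
$E(K,k,\theta)$. By Lemmas~\ref{lem:fixed-time}
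and~\ref{lem:intermediate}, this removes measure at most
$C(1/K+K\theta)$, which is less than $\varepsilon$ for suitable $K$ and
$\theta$.

Consider a remaining collision, and suppose for instance that $u_q=u_+$.
Some particle $q'$ within distance $K$ of $q$ has $u_{q'}>u_q$, and
$u_{q'}\leq u_q+2K\sigma$ by Lemma~\ref{lem:collision}. At least
$\theta k$ particles within distance $k$ of $q$ have velocities in
$[u_q,u_{q'}]$. The same argument, applied to the other particle of the
collision, handles the lower interval.
\end{proof}

\subsection{Construction of a stationary measure}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Suppose that $\gamma(\mathcal N)>0$. Choose a compact set
$\mathcal K\subset\mathcal N$ with $\gamma(\mathcal K)=3\varepsilon>0$,
and take $K,\theta$ from Lemma~\ref{lem:balanced}. For an integer
$k\geq4K$, let $\mathcal U_k$ be the open $1/k$-neighbourhood of
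$\mathcal K$ in a metric for $\X$. Choose $n=n(k)$ sufficiently large.
Then the set $B$ of $(K,k,\theta)$-balanced pairs with
$\xi_{p,t}\in\mathcal U_k$ has $\omega(B)\geq\varepsilon$.

Let $\Theta$ be the set of triples $(I,t,b)$, where $I=[a,a+r)$ is a
dyadic interval and $(t,b)\in\R^2$. Give it the infinite measure
$m=L^{-2}(\text{counting measure}\otimes\Leb)$. Define
\begin{align*}
        \Phi(I,t,b)&=\Bigl\{\Bigl(\frac{u_x-a}r,\,\ell_x(t)-b\Bigr):
        x\in P\Bigr\}\in\X,\\
        S_{s,y}(I,t,b)&=\Bigl(I,\ t+\frac sr,\ b+\frac{as}r+y\Bigr).
\end{align*}
The maps $S_{s,y}$ form an action of $\R^2$ which preserves $m$, and
$\Phi\circ S_{s,y}=T_{s,y}\circ\Phi$.

For $(p,t)\in B$ with partner $q$, let $I(p,t)$ be the dyadic interval
which contains $u_p$ and has length $r\in[\sigma_{pq},2\sigma_{pq})$. Put
\[
        \widetilde B=\bigl\{(I(p,t),t,b):(p,t)\in B,\
        |b-\ell_p(t)|<1/2\bigr\}.
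\]
By sparseness, each triple arises from at most two particles, so
$m(\widetilde B)\geq\varepsilon/2$. Also
$\Phi(\widetilde B)\subset W\mathcal U_k$, where $W$ is the compact set of
maps \eqref{eq:frame} with $1/2\leq|\alpha|\leq1$ and
$|\beta|,|\delta|\leq1$.

Consider the open set
\[
        U=\bigcup_{|s|,|y|<k}S_{s,y}\widetilde B .
\]
We claim that $m(U)\leq M$, where $M$ depends only on $K$ and $\theta$.
Let $(I,t',b')\in U$, with $I=[a,a+r)$. The balanced collision from which
this triple comes provides two groups of at least $\theta k$ particles.
Every particle $x$ in these groups satisfies
\begin{equation}
\label{eq:groups}
        |u_x-a|\leq4Kr,\qquad
        |\ell_x(t')-b'|\leq(k+1)+4Kk+k\leq7Kk,
\end{equation}
and particles $x,x'$ from different groups satisfy
\begin{equation}
\label{eq:between}
        r/2<\sigma_{xx'}\leq5Kr .
\end{equation}
By \eqref{eq:separation}, $k/r\leq L$. Thus $|t'|\leq2L$, and then
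$|b'|\leq4L$ by \eqref{eq:groups}.

Now fix $(t',b')$. At most $28Kk$ particles are within distance $7Kk$ of
$b'$ at time $t'$. Each interval $I$ with $(I,t',b')\in U$ accounts for at
least $\theta^2k^2$ pairs of them. Conversely, by \eqref{eq:between} and
\eqref{eq:groups}, a pair determines $r$ up to $O(K)$ choices, and then
$a\in r\Z$ up to $O(K)$ choices. Hence there are $O(K^4/\theta^2)$ such
intervals. Integration over $(t',b')$ proves the claim.

Define a measure on $\X$ by
\[
        \mu_k=\Phi_*\Bigl(\frac1{4k^2}\int_{(-k,k)^2}
        (S_{s,y})_*(m|_U)\,ds\,dy\Bigr).
\]
Its mass is at most $M$. The measure in parentheses agrees with $m$ on
$\widetilde B$, so $\mu_k(W\overline{\mathcal U_k})\geq\varepsilon/2$. For
fixed $(s,y)$, the total variation of $(T_{s,y})_*\mu_k-\mu_k$ tends to
zero as $k\to\infty$. Hence any weak limit point $\mu_\infty$ of $(\mu_k)$
is a finite stationary measure. The compact sets
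$W\overline{\mathcal U_k}$ decrease to $W\mathcal K$, and therefore
$\mu_\infty(W\mathcal K)\geq\varepsilon/2$. This is impossible, since
$W\mathcal K\subset\mathcal N$.
\end{proof}

\subsection{Typical collisions}

\begin{corollary}
\label{cor:typical}
For $\gamma$-almost every $\xi$, the following hold.
\begin{enumerate}
\item $\xi(\{0\}\times\R)\geq2$.
\item There is a finite measure $\nu_\xi$ on $\R$ such that, as the
integer $K$ tends to infinity,
\[
        \frac1K\sum_{(v,y)\in\xi}\delta_{(v,y/K)}
        \longrightarrow\nu_\xi\otimes\Leb\quad\text{vaguely},\qquad
        F_K(\xi)\longrightarrow F(\xi):=\nu_\xi(\R).
\]
\end{enumerate}
Moreover, $\int F^{-1}\,d\gamma<\infty$.
\end{corollary}

\begin{proof}
The property that every particle shares its velocity with another is
invariant under changes of frame. By Propositions~\ref{prop:parallel}
and~\ref{prop:transfer} it holds $\gamma$-almost everywhere. Applying it
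to a particle at the origin gives (1).

Property (2) is also invariant under changes of frame. For a random sparse
configuration which is invariant and ergodic under spatial translations,
it follows from the ergodic theorem, and $\nu_\xi\otimes\Leb$ is the
intensity measure. By ergodic decomposition, (2) holds almost surely for
every stationary probability measure, and
Proposition~\ref{prop:transfer} applies again.

Finally, $F_K^{-1}$ is continuous on $\X_*$, so
$\int F_K^{-1}\,d\gamma\leq C$ by Lemma~\ref{lem:fixed-time}. Fatou's
lemma gives the last assertion.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Gaps between speeds and completion}
\label{sec:completion}

Part (1) of Corollary~\ref{cor:typical} will produce a gap in the relative
speeds of the neighbours of a typical particle, with only a small density
$d$ of neighbours below the gap. Part (2) will show that, when one of
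these neighbours collides with the particle, the total density nearby is
$O(d)$. Such collisions make a fixed contribution to
$\int F^{-1}\,d\gamma$, however small $d$ is. This is incompatible with
the finiteness of the integral.

\subsection{From neighbours to collisions}

Let $K\geq1$ be an integer, and put $H=2K+1$. A \emph{neighbour} of
$(p,t)\in\Omega$ is a particle $q\neq p$ with $|\Delta_{pq}(t)|<H/2$.
Given a neighbour $q$, let $j\in[-K,K]$ be the integer nearest to
$\Delta_{pq}(t)$, and put
\[
        t'=t-\frac j{u_q-u_p}.
\]
Apart from a null set of times, which we ignore, $p$ and $q$ collide at
time $t'$. Let $\xi(p,q,t)=\xi_{p,t'}\in\X_*$ be given by
\eqref{eq:view}. If $x\in P$ corresponds to the particle $(v,y)$ of this
configuration, then
\begin{equation}
\label{eq:dictionary}
        \sigma_{px}=|v|\sigma_{pq},\qquad \Delta_{px}(t)=y+jv .
\end{equation}

\begin{lemma}
\label{lem:transport}
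For every bounded Borel function $f\geq0$ on $\X_*$,
\[
        \int_\Omega\frac1H\sum_qf(\xi(p,q,t))\,d\omega(p,t)
        \leq\int f\,d\gamma_n+o(1)\qquad(n\to\infty),
\]
where the sum is over the neighbours of $(p,t)$.
\end{lemma}

\begin{proof}
Fix one of the $H$ values of $j$. For each $p,q$, the map $t\mapsto t'$ is
a translation. The map $(p,q,t)\mapsto(p,t')$ is injective, because
partners are unique. By \eqref{eq:separation}, $|t'|\leq L+o(L)$. The
pairs $(p,t')$ with $|t'|\leq L$ contribute at most $\int f\,d\gamma_n$,
and the others contribute $o(1)$. Now average over $j$.
\end{proof}

\subsection{Choice of parameters}

Fix $0<\varepsilon<1$. By Corollary~\ref{cor:typical}, we can choose
successively $\theta\in(0,\varepsilon)$, $K_0\geq1$,
$\theta'=\theta/K_0$ and $A>1$ such that
\begin{gather*}
        \int_{\{F<\theta\}}F^{-1}\,d\gamma<\varepsilon,\qquad
        \gamma\bigl\{\xi:\xi(\{0\}\times(-K_0,K_0))\leq1\bigr\}
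        <\varepsilon\theta,\\
        \gamma\bigl\{\xi:\nu_\xi((-A,A))\leq F(\xi)/2\bigr\}
        <\varepsilon\theta' .
\end{gather*}
For the last choice we use that $F>0$ almost everywhere. Define a bounded
continuous function on $(0,\infty)$ by
\[
        g(z)=\min\Bigl\{\frac1{\theta'},\
        \Bigl(\frac1z-\frac1\theta\Bigr)_+\Bigr\}.
\]
Then $\int g(F)\,d\gamma<\varepsilon$.

Let $\mathcal G_1$ be the open subset of $\X_*$, depending on $K$, on
which
\[
        \xi\bigl\{(v,y):|v|<A,\ |y+jv|<H/2\bigr\}>1+\frac H2F_K(\xi)
        \qquad\text{for all integers }|j|\leq K .
\]
Suppose that $\xi$ satisfies Corollary~\ref{cor:typical}(2) and that
$\nu_\xi((-A,A))>F(\xi)/2$. Then $\xi\in\mathcal G_1$ for all large $K$.
Indeed, let $K\to\infty$ along any sequence for which $j/K$ converges, and
divide both sides by $K$. The lower limit of the left side is at least
$2\nu_\xi((-A,A))$, while the right side tends to $F(\xi)$.

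We may thus fix $K\geq\max\{4(K_0+1),\,8/\theta\}$ so large that
\begin{equation}
\label{eq:choice1}
        \int g(F_K)\,d\gamma<\varepsilon,\qquad
        \gamma(\X_*\setminus\mathcal G_1)<\varepsilon\theta' .
\end{equation}
Finally, choose an integer $s$ with $2^s\theta'>1$, and put
$\eta=\min\{A^{-s},1/K\}$. The open set
\[
        \mathcal G_2=\bigl\{\xi\in\X_*:
        \xi\bigl((-\eta,\eta)\times(-K_0,K_0)\bigr)\geq2\bigr\}
\]
satisfies
\begin{equation}
\label{eq:choice2}
        \gamma(\X_*\setminus\mathcal G_2)<\varepsilon\theta .
\end{equation}
By weak convergence, \eqref{eq:choice1} and \eqref{eq:choice2} remain true
with $\gamma_n$ in place of $\gamma$, for all large $n$.

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $(p,t)\in\Omega$ \emph{good} if the following hold.
\begin{enumerate}[label=(\alph*)]
\item It has at least $\theta H$ neighbours.
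\item Fewer than $\theta'H/2$ neighbours $q$ have
$\xi(p,q,t)\notin\mathcal G_1$.
\item Fewer than $\theta H/8$ neighbours $q$ have
$\xi(p,q,t)\notin\mathcal G_2$.
\item It does not belong to $E(K_0+1,K,3\theta')$.
\end{enumerate}
Each condition fails on a set of measure at most $C\varepsilon+o(1)$. For
(a) this follows from Lemma~\ref{lem:fixed-time}, for (b) and (c) from
Lemma~\ref{lem:transport} and Markov's inequality, and for (d) from
Lemma~\ref{lem:intermediate}. Hence the good pairs have measure at least
$2c-C\varepsilon-o(1)$.

Fix a good pair $(p,t)$, and put
\[
        D(r)=\frac1H\,\#\{\text{neighbours }q:\sigma_{pq}\leq r\}.
\]
At most two neighbours have the same speed relative to $p$, and
$\theta H\geq16$. By (a) and (c), among the $\lceil\theta H/8\rceil$
neighbours of smallest relative speed there is $q_0$ with
\[
        \xi(p,q_0,t)\in\mathcal G_2,\qquad D(\sigma_0)\leq\theta/4,
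        \qquad\text{where }\sigma_0=\sigma_{pq_0}.
\]
By \eqref{eq:dictionary}, there is a particle $x\neq p$ with
$\sigma_{px}<\eta\sigma_0$ and $|\Delta_{px}(t)|\leq K_0+1$. Condition (d)
then gives
\[
        D(A^{-s}\sigma_0)\geq D(\sigma_{px})\geq3\theta'K/H\geq\theta' .
\]
Since $2^s\theta'>1$, the function $D$ cannot double at each of the $s$
steps from $A^{-s}\sigma_0$ to $\sigma_0$. Thus there is
$r=A^{-i}\sigma_0$, with $1\leq i\leq s$, such that $d=D(r)$ satisfies
\[
        d\geq\theta',\qquad D(Ar)\leq\min\{2d,\theta/4\}.
\]

By (b), at least $dH/2$ neighbours $q$ have $\sigma_{pq}\leq r$ and
$\xi(p,q,t)\in\mathcal G_1$. For each of them, \eqref{eq:dictionary} and
the definition of $\mathcal G_1$ give
\[
        F_K(\xi(p,q,t))<2D(A\sigma_{pq})\leq2D(Ar)\leq\min\{4d,\theta/2\},
\]
and hence $g(F_K(\xi(p,q,t)))\geq1/(8d)$. Therefore every good pair
satisfies
\[
        \frac1H\sum_qg\bigl(F_K(\xi(p,q,t))\bigr)\geq\frac1{16}.
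\]

Integrate over the good pairs, apply Lemma~\ref{lem:transport} and
\eqref{eq:choice1}, and let $n\to\infty$. We obtain
\[
        \frac{2c-C\varepsilon}{16}\leq\varepsilon .
\]
Here $c>0$ is fixed, $C$ is absolute, and $\varepsilon$ is arbitrary. This
contradiction proves the theorem.
\end{proof}

\end{document}
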